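# The rate of Gromov–Hausdorff collapse of Calabi–Yau fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ricci-flat Kähler metrics collapse along a holomorphic fibration, with the Kähler class of the fibres of size $t$. We prove that their Gromov–Hausdorff distance to the limit lies between $c\sqrt t$ and $C\sqrt t\,\log^2(1/t)$. There is no assumption on the dimensions, the singular fibres, the singularities of the base, or projectivity.

## 1. Introduction

Let $M$ be a compact connected Kähler manifold of dimension $m$ with $c_1(M)=0$. Let $f:M\to N$ be a surjective holomorphic map with connected fibres onto a normal Kähler space of dimension $0<n<m$, and put $k=m-n$. Fix Kähler forms $\chi$ on $N$ and $\kappa$ on $M$. Let $\omega_t$ be the Ricci-flat Kähler metric in $[f^*\chi+t\kappa]$, and let $d_t$ be its distance function.

Let $D\subset N$ be the union of $N_{\rm sing}$ and the critical values of $f$. Put $N^\circ=N\setminus D$ and $M^\circ=f^{-1}(N^\circ)$. As $t\to0$, the metrics $\omega_t$ converge on $M^\circ$ to the pullback of a Kähler metric $\omega$ on $N^\circ$. Let $d_0$ be the length metric of $(N^\circ,\omega)$.

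**Previous results.** Gross, Tosatti and Zhang [GTZ] treated projective $M$ with abelian fibres and $n=1$. They proved that $(M,d_t)$ converges to the completion of $(N^\circ,d_0)$, and that this completion is homeomorphic to $N$. For projective $M$ and rational classes, Song, Tian and Zhang [STZ] proved the convergence in all dimensions. In the same setting, Székelyhidi [Sz] proved that the limit is always homeomorphic to $N$, and that $D$ has Hausdorff codimension at least two.

These theorems give no rate. Quantitative information is available in special cases:

- Gluing constructions describe $\omega_t$ on elliptic K3 surfaces [GW, CVZ] and on threefolds with a Lefschetz K3 fibration [Li1].
- Li [Li2] bounded the diameters of all fibres by $C\sqrt t$ when $n=1$ and the fibres have at worst canonical singularities.

To my knowledge, no rate was known for general fibrations, even with smooth base.

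**Theorem.** *In the setting above, the following hold.*

**(a)** *The metric $d_0$ extends to a metric on $N$ inducing its topology, and $d_t(x,x')\to d_0(f(x),f(x'))$ uniformly on $M\times M$.*

**(b)** *There are $c,C>0$ such that for all small $t$,*
$$c\sqrt t\ \le\ d_{GH}\big((M,d_t),(N,d_0)\big)\ \le\ C\sqrt t\,\log^2(1/t).$$

**(c)** *For each compact $K\subset N_{\rm reg}$ there is $C_K$ such that for all small $t$ and all $x,x'\in f^{-1}(K)$,*
$$\big|d_t(x,x')-d_0(f(x),f(x'))\big|\le C_K\sqrt t\,\log^2(1/t).$$
*In particular, if $N$ is smooth, this holds on all of $M\times M$, and every fibre has $d_t$-diameter $O(\sqrt t\log^2(1/t))$.*

Parts (b) and (c) are the main new results. By (b), the exponent of convergence is exactly $1/2$ for every fibration. I do not claim that the power of the logarithm is optimal. Part (a) removes projectivity and rationality from the convergence and homeomorphism theorems of [STZ, Sz]. Those theorems are not used in the proof.

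**Method.** Section 3 shows that on a Ricci-flat Kähler manifold, however collapsed, a potential of size $\varepsilon$ increases distances by at most about $\sqrt\varepsilon\log(1/\varepsilon)$, off a very small set. (For qualitative stability of distances in a fixed Kähler class, see [GSS1].) Sections 4 and 5 compare $\omega_t$ with $\omega_{t/2}$ through a potential of size $\varepsilon\approx t\log^2(1/t)$. Section 6 sums over dyadic values of $t$.

## 2. Conventions and quoted results

We omit $f^*$ from the notation. Put $d^cu=-du\circ J$. For a Kähler metric $\eta$ we then have $\Delta u=\operatorname{tr}_\eta dd^cu$, and $|\nabla u|\le1$ if and only if $du\wedge d^cu\le\eta$. Positive constants $c,C$ may change from line to line.

Let $\mu$ be the normalized volume form of $\omega_t$, which is independent of $t$. Put $\nu=f_*\mu$. For $y\in N^\circ$, let $\mu_y$ be the conditional probability measure on $F_y=f^{-1}(y)$. Rescale $\kappa$ so that $\int_{F_y}\kappa^k=1$. The Ricci-flat metric $\theta_y\in[\kappa|_{F_y}]$ then satisfies $\theta_y^k=\mu_y$. Write
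$$\omega_t=\chi+t\kappa+dd^c\varphi_t,\qquad \int\varphi_t\,d\mu=0.$$

We use the following known facts; see [To3, §3] for a survey in this generality.

**(K1)** For $t\le1$ we have $\operatorname{diam}(M,d_t)\le R$ [To1], $|\varphi_t|\le C$ [DPa, EGZ], and $\omega_t\ge c\chi$ [To2].

**(K2)** There is a bounded $\chi$-psh function $\varphi$ on $N$ with $\varphi_t\to\varphi$ in $L^1(M)$. The form $\omega=\chi+dd^c\varphi$ is Kähler on $N^\circ$, and $\omega^n$ is a constant multiple of $\nu$. On each compact subset of $M^\circ$ we have $\omega_t\to\omega$ uniformly and $\omega_t\ge c(\chi+t\kappa)$ [ST, To2, TWY].

Let $Y$ be a closed Riemannian manifold of real dimension $2j$ with $\operatorname{Ric}\ge0$ and diameter at most $R$. Let $\mu$ be its normalized volume, and let $p_\tau$ be the kernel of $P_\tau=e^{\tau\Delta}$ with respect to $\mu$. The following hold, with constants depending only on $j$.

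**(H1)** $\mu(B(x,r))\ge(r/R)^{2j}$ for $r\le R$ (Bishop–Gromov).

**(H2)** $p_\tau\le C(1+R^2/\tau)^j$, $\;p_{R^2}\ge c$, and $\int|\nabla p_\tau|^2/p_\tau\,d\mu\le j/\tau$. Also $\tau^jp_\tau$ is nondecreasing in $\tau$ [LY].

**(H3)** $|\nabla P_\tau g|^2+\frac\tau j(\Delta P_\tau g)^2\le P_\tau|\nabla g|^2$ [BL].

**(H4)** $\int|g-a|\,d\mu\le CR\int|\nabla g|\,d\mu$ if $a$ is a median of $g$ [Bu].

Finally, we use the Moser–Trudinger inequality of Dinh, Marinescu and Vu [DMV].

**(MT)** Let $u\in W^{1,2}(B_1)$ have mean zero, where $B_1\subset\mathbb C^j$. If $du\wedge d^cu$ is bounded above by a closed positive current of mass at most $1$, then $\int_{B_{1/2}}e^{cu^2}dV\le C$.

**Lemma 2.1.** *On $Y$ as above, let $g\in L^1$ be bounded above. Suppose $\Delta g\ge-a-b1_S$ as distributions, where $a,b\ge0$. Then, almost everywhere,*
$$g\le\int g\,d\mu+CR^2\big(a+b\,\mu(S)^{1/(j+1)}\big).$$

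*Proof.* We have $g\le P_{R^2}g+aR^2+b\int_0^{R^2}P_\tau1_S\,d\tau$. By (H2), $P_\tau1_S\le\min\{1,C(R^2/\tau)^j\mu(S)\}$, so the integral is at most $CR^2\mu(S)^{1/(j+1)}$. Also by (H2), $P_{R^2}g\le\sup g-c(\sup g-\int g\,d\mu)$. Take the essential supremum. ∎

## 3. Potentials control distances

**Proposition 3.1.** *Let $(Y,\eta)$ be a compact Ricci-flat Kähler manifold of complex dimension $m$ and diameter at most $R$. Let $Y^\circ$ be the complement of a proper analytic subset, and let $0<\sigma\le\varepsilon\le\frac12$. On $Y^\circ$, let $v$ be bounded and locally Lipschitz, and let $\psi$ be smooth and bounded above. Suppose*
$$dv\wedge d^cv\le(1+\varepsilon)\eta+dd^c\psi\ \text{ a.e.},\qquad\int(|\psi|-\varepsilon)_+\,d\mu\le\sigma^{2m+3}.$$
*Then $\tilde v=P_{8\sigma}v$ satisfies, with $C=C(m,R)$ and for all $x,x'\in Y$,*
$$\|v-\tilde v\|_{L^2(\mu)}\le C\sqrt\sigma,\qquad|\tilde v(x)-\tilde v(x')|\le d_\eta(x,x')+C\sqrt\varepsilon\log(1/\sigma).$$

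*Proof.* **Step 1: truncation.** The function $\psi$ extends to a $(1+\varepsilon)\eta$-psh function on $Y$. Taking traces gives $\int_{Y^\circ}|\nabla v|^2d\mu\le2m$. Analytic sets are removable for $W^{1,2}$, so $v\in W^{1,2}(Y)$. The first assertion follows from $\|v-P_\tau v\|_2\le\sqrt\tau\,\|\nabla v\|_2$.

Since $\Delta\psi\ge-2m$, (H2) gives $\psi\le P_\sigma\psi+2m\sigma\le C\varepsilon$. Thus $\psi'=\max(\psi,-2\varepsilon)$ satisfies $|\psi'|\le C\varepsilon$. The current $T=(1+\varepsilon)\eta+dd^c\psi'$ is positive. It dominates $dv\wedge d^cv$ on the open set $G=Y^\circ\cap\{\psi>-2\varepsilon\}$, and $\mu(Y\setminus G)\le\sigma^{2m+2}$.

**Step 2: the heat kernel on vector fields.** Fix $x$ and a unit vector $e\in T_xY$, and write $p=p_\tau(x,\cdot)$. Let $\xi$ solve the heat equation of the connection Laplacian on vector fields, with initial value $e\,\delta_x$. Kato's inequality gives $|\xi|\le p$. Since $\operatorname{Ric}=0$, the heat flow commutes with $\nabla$ and $\operatorname{div}$. In particular
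$$\langle\nabla P_\tau v(x),e\rangle=\int dv(\xi)\,d\mu.$$
For $\tau\ge\sigma$, the contribution of $Y\setminus G$ is at most $C\sigma^{-m}\mu(Y\setminus G)^{1/2}\le C\sigma$.

Recall that $dd^cg(X,JX)=\nabla^2g(X,X)+\nabla^2g(JX,JX)$. By Cauchy–Schwarz and the positivity of $T$,
$$\Big(\int_Gdv(\xi)\,d\mu\Big)^2\le\int\frac{T(\xi,J\xi)}p\,d\mu\le1+\varepsilon+\int\psi'\operatorname{div}\operatorname{div}\frac{\xi\otimes\xi+J\xi\otimes J\xi}{p}\,d\mu.$$
Ricci-flatness gives
$$\nabla_i\nabla_j(\xi^i\xi^j)=2\langle\xi,\nabla\operatorname{div}\xi\rangle+(\operatorname{div}\xi)^2+\nabla_i\xi^j\nabla_j\xi^i.$$
Together with $|\xi|\le p$, this yields
$$\Big|\operatorname{div}\operatorname{div}\frac{\xi\otimes\xi}p\Big|\le C\Big(|\nabla\operatorname{div}\xi|+\frac{|\nabla\xi|^2+|\nabla p|^2}p+|\nabla^2p|\Big).$$
Let $E(x,\tau)$ be the maximum, over unit vectors $e$, of the integral of the last bracket. The field $J\xi$ is the solution associated with $Je$. Therefore
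$$|\nabla P_\tau v|^2(x)\le1+C\varepsilon\big(1+E(x,\tau)\big)\qquad(\tau\ge\sigma).\tag{3.1}$$

**Step 3: we show that $\int_\tau^{2\tau}E(x,r)\,dr\le C$.** Since $\xi$ is linear in $e$, it suffices to treat each vector of a fixed orthonormal basis.

Let $\zeta$ be a function or vector field solving the heat equation, and put $I_\zeta(\tau)=\int|\zeta|^2/p\,d\mu$. Direct computation gives
$$(\partial_\tau-\Delta)\frac{|\zeta|^2}p=-2p\,|\nabla(\zeta/p)|^2,\qquad\nabla\zeta=p\nabla(\zeta/p)+\frac{\nabla p}p\otimes\zeta.$$
Hence $I_\zeta'=-2\int p|\nabla(\zeta/p)|^2d\mu\le0$.

For $\zeta=\xi$ we have $I_\xi\le1$ and $\int|\nabla\xi|^2/p\,d\mu\le-I_\xi'+2m/\tau$. Thus
$$\int_{\tau/2}^{2\tau}\!\int\frac{|\nabla\xi|^2}p\,d\mu\,dr\le C.$$
Monotonicity now gives $I_{\operatorname{div}\xi}(\tau)\le C/\tau$. By (H2), also $I_{\nabla p}(\tau)\le m/\tau$.

For $\zeta=\operatorname{div}\xi$ and $\zeta=\nabla p$, Cauchy–Schwarz gives
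$$\int|\nabla\zeta|\,d\mu\le(-I_\zeta')^{1/2}+(mI_\zeta/\tau)^{1/2}.$$
The integral of the right side over $[\tau,2\tau]$ is at most $C(\tau I_\zeta(\tau))^{1/2}\le C$. This bounds all the terms of $E$.

**Step 4: a path in space-time.** For $r\in[\tau,2\tau]$, (H2) gives $p_{4\tau-r}\le2^mp_{4\tau}$. By (H3), (3.1) and Step 3, for $\tau\ge\sigma$,
$$|\nabla P_{4\tau}v|^2\le\frac1\tau\int_\tau^{2\tau}P_{4\tau-r}|\nabla P_rv|^2\,dr\le1+C\varepsilon(1+1/\tau).$$
Put $U(x,\tau)=P_\tau v(x)$, and apply (H3) to $P_{\tau/2}v$ at time $\tau/2$. We obtain
$$|\nabla U|^2+\frac\tau{2m}(\partial_\tau U)^2\le1+\frac{C\varepsilon}\tau\qquad(8\sigma\le\tau\le4+R).\tag{3.2}$$

For $8\sigma\le\tau\le8\varepsilon$ this gives $|\partial_\tau U|\le C\sqrt\varepsilon/\tau$. Hence
$$|U(\cdot,8\sigma)-U(\cdot,8\varepsilon)|\le C\sqrt\varepsilon\log(1/\sigma).$$

Let $\gamma:[0,l]\to Y$ be a unit speed minimizing geodesic from $x$ to $x'$. Put $\tau(r)=8\varepsilon+\sqrt\varepsilon\min(r,l-r)$. By (3.2) and Cauchy–Schwarz,
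$$\Big|\frac d{dr}U(\gamma(r),\tau(r))\Big|\le\Big(1+\frac{C\varepsilon}{\tau(r)}\Big)^{1/2}\Big(1+\frac{2m\varepsilon}{\tau(r)}\Big)^{1/2}\le1+\frac{C\varepsilon}{\tau(r)}.$$
Integration gives $|U(x,8\varepsilon)-U(x',8\varepsilon)|\le l+C\sqrt\varepsilon\log(1/\varepsilon)$, which completes the proof. ∎

## 4. The degenerating fibres

### 4.1. A weight on the base

Choose local generators $g_{ab}$ of the ideal of $D$ on a finite cover of $N$, and smooth cutoffs $\eta_a$ with $\sum\eta_a^2=1$. Put
$$\ell=C_0-\log\sum\eta_a^2|g_{ab}|^2,$$
with $C_0$ chosen so that $\ell\ge1$. This is a smooth exhaustion of $N^\circ$, and $-\ell$ is quasi-psh, as in [DP, Lemma 2.1]. Thus
$$dd^c\ell\le C\chi,\qquad|d\ell|_\chi\le e^{C\ell},\qquad\int e^{c\ell}d\mu<\infty.\tag{4.1}$$

The function $\chi^n\wedge\kappa^k/\mu$ is locally comparable to the sum of the squared moduli of the Jacobian minors of $f$. Their common zeros lie in $f^{-1}(D)$. By the Nullstellensatz, this function therefore lies between $e^{-C\ell}$ and $C$. It follows that
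$$c\chi^n\le\nu\le e^{C\ell}\chi^n,\qquad e^{-C\ell}\kappa^k\le\mu_y\le e^{C\ell}\kappa^k,\qquad c\chi\le\omega\le e^{C\ell}\chi.\tag{4.2}$$
The last pair of bounds uses (K1) and (K2). By (4.1) and (4.2), $\int(\nu/\chi^n)^c\,d\nu<\infty$. So $\nu$ has $L^p$ density for some $p>1$, both with respect to $\chi^n$ and on any resolution of $N$.

Let $\varpi=-dd^c\log\nu$, computed in holomorphic coordinates on $N^\circ$. This is twice the Ricci form of $\omega$.

**Lemma 4.1.** *There are smooth functions $h,w$ on $N^\circ$ with $|h|\le C\ell$, $w\le0$, $\int e^{-cw}d\mu<\infty$, and*
$$\varpi\le C\chi+dd^ch,\qquad0\le f_*\kappa^{k+1}\le C\chi+dd^cw.$$

*Proof.* Take a resolution $N'\to N$ by blow-ups that is an isomorphism over $N_{\rm reg}$. It carries a Kähler form $\chi'$ which on $N^\circ$ equals $C\chi+dd^cg_0$, where $g_0\le0$ has logarithmic poles along the exceptional divisor. By the Nullstellensatz and (4.2), $|g_0|+|\log(\nu/\chi'^n)|\le C\ell$. Since $\varpi\le C\chi'-dd^c\log(\nu/\chi'^n)$, we obtain $h$.

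Resolving the map $M\dashrightarrow N'$ shows that $f_*\kappa^{k+1}$ extends to a closed positive current on $N'$. This current is a smooth form plus $dd^cw_0$, with $w_0\le0$ quasi-psh. Take $w=w_0+Cg_0$. Its pullback extends to a quasi-psh function on $M$, so it is exponentially integrable by Skoda's theorem. ∎

### 4.2. Concentration on the fibres

We transfer (MT) to analytic sets by finite projections. Such projections are also used to estimate distances in [GSS2].

**Lemma 4.2.** *Let $\pi:V\to B_r\subset\mathbb C^j$ be an analytic branched cover of degree at most $q$. Off a nowhere dense analytic subset of $V$, let $u$ be bounded and locally Lipschitz, with $du\wedge d^cu\le T$ for a smooth form $T$. Suppose $\pi_*T$ extends to a closed positive current on $B_r$ of mass at most $\lambda r^{2j-2}$. Then there is a set $\Lambda\subset\mathbb R$ with at most $q$ points such that*
$$\int_{\pi^{-1}(B_{r/2})}\exp\big(c\operatorname{dist}(u,\Lambda)^2/\lambda\big)\,\pi^*dV\le Cq\,r^{2j}.$$

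*Proof.* Let $u_1(z)\le u_2(z)\le\cdots$ be the values of $u$ on $\pi^{-1}(z)$. Off an analytic set, each $u_i$ is locally Lipschitz, and $du_i$ agrees almost everywhere with the differential of one of the local branches of $u$. Thus $du_i\wedge d^cu_i\le\pi_*T$, and $u_i\in W^{1,2}(B_r)$. Let $a_i$ be the mean of $u_i$. Apply (MT) to $(u_i(rz)-a_i)/\sqrt\lambda$, and take $\Lambda=\{a_i\}$. ∎

Part (i) of the next lemma extends to several parameters the upper diameter bound of Li and Tosatti [LT].

**Lemma 4.3.** *There is $C$ such that the following hold for all $y\in N^\circ$ and all $b\ge\ell(y)$.*

(i) $\operatorname{diam}(F_y,\theta_y)^2\le C\ell(y)$.

(ii) *Let $u$ be Lipschitz on $F_y$, with $du\wedge d^cu\le T$ for a smooth closed $(1,1)$-form $T\in[\kappa|_{F_y}]$. If $a$ is a $\mu_y$-median of $u$, then $\mu_y\{|u-a|>C\sqrt b\}\le e^{-b}$.*

(iii) *If $g$ is smooth and $\kappa$-psh on $F_y$ with $\sup g=0$, then $\mu_y\{g<-Cb\}\le e^{-b}$. Consequently $\int|g|\,d\mu_y\le C\ell(y)$.*

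*Proof.* **Uniform charts.** The fibres $F_y$ all have the same volume. By Bishop's theorem, every Hausdorff limit $V$ of such fibres is analytic of pure dimension $k$.

At $x\in V$, choose generic coordinates on $M$ centred at $x$. For every coordinate projection $\pi_I$ to $\mathbb C^k$, the point $x$ is then isolated in $V\cap\pi_I^{-1}(0)$. So there are products of balls $U_I\times U_I'$ around $x$ such that $V$ misses $\overline{U_I}\times\partial U_I'$. The same holds for every $F_y$ close to $V$. For these fibres, $\pi_I:F_y\cap(U_I\times U_I')\to U_I$ is a branched cover, with degree bounded in terms of the volume. On $W=\bigcap_I(\frac12U_I\times U_I')$ we have $\kappa^k\le C\sum_I\pi_I^*dV$.

Each $V$ is compact, and so is the set of all limits $V$. Hence finitely many such sets $W$ suffice to cover all the fibres in this way.

For $u$ as in (ii), the currents $(\pi_I)_*T$ have mass at most $C\int_{F_y}T\wedge\kappa^{k-1}=C$. Lemma 4.2 and (4.2) give a set $\Lambda$ with at most $q$ points, where $q$ is independent of $y$ and $u$, such that
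$$\mu_y\{\operatorname{dist}(u,\Lambda)\ge r\}\le e^{C\ell(y)-cr^2}\qquad(r>0).\tag{4.3}$$

**(i)** Let $R_y$ be the diameter. Take for $u$ a $\theta_y$-distance function with range $[0,R_y]$. At some point, $\operatorname{dist}(u,\Lambda)\ge R_y/(2q)$. On the ball of radius $R_y/(4q)$ about that point, $\operatorname{dist}(u,\Lambda)\ge R_y/(4q)$. This ball has measure at least $(4q)^{-2k}$ by (H1). So (4.3) gives $R_y^2\le C\ell(y)$.

**(ii)** Let $r=K\sqrt b$, with $K$ a large constant, and put $S=\{\operatorname{dist}(u,\Lambda)\ge r\}$. The interval $[a,a+(q+1)(2r+2)]$ contains an interval $[a',a'+1]$ at distance at least $r$ from $\Lambda$.

The function $\min\{(u-a')_+,1\}$ has $0$ as a median, and its gradient vanishes off $S$. Also $\int|\nabla u|^2_{\theta_y}d\mu_y\le k$. By (H4), (i) and (4.3),
$$\mu_y\{u\ge a'+1\}\le C\sqrt b\,\mu_y(S)^{1/2}\le\tfrac12e^{-b}$$
if $K$ is large. Apply the same argument to $-u$.

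**(iii)** Work in a chart $W$ containing a maximum point of $g$, and let $\phi$ be a local potential of $\kappa$. The function $(\pi_I)_*e^{g+\phi}$ is psh, so the submean inequality gives $\int_{F_y}e^g\kappa^k\ge c$. By (4.2), $\mu_y\{g\ge-C\}>e^{-C'\ell(y)}$ for some $C'\ge1$.

Put $b'=C'b$, $Q=Kb'$ and $u=2\sqrt Q\,e^{g/(2Q)}$. Then
$$du\wedge d^cu=Q^{-1}e^{g/Q}dg\wedge d^cg\le\kappa+dd^c(Qe^{g/Q}).$$
By (ii), $u$ oscillates by at most $C\sqrt{b'}$ on a set of measure at least $1-e^{-b'}$. This set meets $\{g\ge-C\}$. If $K$ is large, it follows that $u\ge\sqrt Q$ on this set, that is, $g\ge-2Q\log2$. ∎

### 4.3. A Kähler form that is Ricci-flat on most fibres

**Proposition 4.4.** *For every $L\ge1$ there is a Kähler form $\Theta=\kappa+CL\chi+dd^c\hat\rho$ on $M$ such that $|\hat\rho|\le CL^2$, and $\Theta|_{F_y}=\theta_y$ whenever $\ell(y)\le L$.*

The positivity argument below follows Braun, Choi and Schumacher [BCS].

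*Proof.* There is a smooth function $\rho$ on $M^\circ$ such that $\theta=\kappa+dd^c\rho$ restricts to $\theta_y$ on every fibre. Normalize it by
$$\sum_{j=0}^k\int_{F_y}\rho\,\theta^j\wedge\kappa^{k-j}=0.$$
Then $f_*\theta^{k+1}=f_*\kappa^{k+1}\ge0$.

On $F_y$, Lemma 4.3(iii) gives $\sup\rho-\int\rho\,d\mu_y\le C\ell$. Since $\Delta_{\theta_y}\rho\le k$, Lemmas 2.1 and 4.3(i) give $\int\rho\,d\mu_y-\inf\rho\le C\ell$. The function $\rho$ vanishes somewhere on each fibre, so $|\rho|\le C\ell$.

For $X\in T_yN^\circ$, let $X^\theta$ be the lift that is $\theta$-orthogonal to the fibre, and put $\gamma_X=\theta(X^\theta,JX^\theta)$. We claim that
$$\Delta_{\theta_y}\gamma_X\le\varpi(X,JX).\tag{4.4}$$
Restrict to a disc with coordinate $z^0$ and $X=\partial/\partial\operatorname{Re}z^0$. Write $\theta=dd^c\Phi$ locally, with fibre coordinates $z^\alpha$. Since $\mu=\nu\wedge\theta^k$ and $\log\mu$ is pluriharmonic,
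$$\tfrac14\gamma_X=\Phi_{0\bar0}-\Phi_{0\bar\beta}\Phi^{\bar\beta\alpha}\Phi_{\alpha\bar0},\qquad\tfrac14\varpi(X,JX)=(\log\det\Phi_{\alpha\bar\beta})_{0\bar0}.$$
A linear change of coordinates preserving $z^0$ arranges $\Phi_{\alpha\bar\beta}=\delta_{\alpha\beta}$ and $\Phi_{0\bar\beta}=0$ at a given point. Differentiating there gives $\varpi(X,JX)-\Delta_{\theta_y}\gamma_X=4\sum|\Phi_{0\bar\alpha\bar\beta}|^2$. This proves (4.4).

Integrating (4.4) shows that $\varpi\ge0$. Also $(k+1)\int\gamma_X\,d\mu_y=(f_*\theta^{k+1})(X,JX)\ge0$. Lemmas 2.1 and 4.3(i) now give $\gamma_X\ge-C_1\ell\,\varpi(X,JX)$. In other words,
$$\theta+C_1\ell\,\varpi\ge0\quad\text{on }M^\circ.$$

On $\{\ell<3L\}$ put
$$\rho_1=\rho+3C_1Lh+KL(2L-\ell).$$
For a large constant $K$, we have $\rho_1\ge1$ on $\{\ell\le\frac32L\}$ and $\rho_1\le-1$ on $\{\frac52L\le\ell<3L\}$. By (4.1) and Lemma 4.1,
$$\kappa+CL\chi+dd^c\rho_1\ge\theta+3C_1L\varpi+\chi>0.$$
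Let $\hat\rho$ be a regularized maximum of $\rho_1$ and $0$, extended by zero to $M$. ∎

## 5. Comparing nearby values of $t$

Fix a large number $A$, and put
$$L=A\log(1/t),\qquad\varepsilon=tL^2.$$
**The constants $c,C$ are independent of $A$ and $t$**, while $t$ is taken small depending on $A$. Thus $e^{-cL}=t^{cA}$ is smaller than any prescribed power of $t$ once $A$ is large.

For a function $g$ on $M^\circ$, write $g=O_*(\delta)$ if
$$\int(|g|-C\delta)_+\,d\mu\le Ce^{-cL}.$$
For example, $w=O_*(L)$. By (4.1), $\mu\{\ell>L\}\le Ce^{-cL}$.

With $\Theta$ as in Proposition 4.4, define fibre averages and a Kähler form on $N^\circ$ by
$$\bar g=f_*(g\,\Theta^k),\qquad\beta=f_*(\omega_t\wedge\Theta^k).$$
Let $s\in[t/2,2t]$.

**Lemma 5.1.**

(i) $\bar\varphi_t=\varphi_t+O_*(tL)$.

(ii) *If $u$ is $1$-Lipschitz for $d_t$, then $\bar u=u+O_*(\sqrt{tL})$ and $d\bar u\wedge d^c\bar u\le\beta$.*

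(iii) $(\beta+s\Theta)^m\ge(1-Ct)\,\omega_s^m$ *on* $\{\ell\le L\}$.

*Proof.* On fibres with $\ell(y)\le L$ we have $\Theta^k=\mu_y$. Apply Lemma 4.3 with $b=L$ to $(\varphi_t-\sup_{F_y}\varphi_t)/t$ and to $u/\sqrt t$. Both $\varphi_t$ and $u$ have bounded oscillation on $M$, so the remaining fibres contribute at most $Ce^{-cL}$. This proves (i) and the first half of (ii).

Let $X^\Theta$ be the $\Theta$-orthogonal lift of $X\in T_yN^\circ$. Expanding in an orthogonal frame gives
$$\beta(X,JX)=\int_{F_y}\Big(|X^\Theta|^2_{\omega_t}+|X^\Theta|^2_\Theta\operatorname{tr}_{\Theta|_{F_y}}(\omega_t|_{F_y})\Big)\Theta^k\ge\int_{F_y}|X^\Theta|^2_{\omega_t}\Theta^k.\tag{5.1}$$
Since $\Theta$ is closed, $d\bar u(X)=\int_{F_y}du(X^\Theta)\,\Theta^k$ for smooth $u$. Hence $|d\bar u|_\beta\le1$. Approximation by smooth functions completes (ii).

For (iii), let $H_x$ be the quotient metric that $\omega_t$ induces on $T_yN^\circ$ at $x\in F_y$. By (5.1), $\beta\ge\int H_x\,d\mu_y(x)$.

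Write $\omega_t^m=V_t\mu$ and $\omega_t^k|_{F_y}=t^kg\,\mu_y$, so that $\int g\,d\mu_y=1$. Then
$$\binom mnH_x^n=t^{-k}V_t\,g(x)^{-1}\nu.$$
The function $\det^{1/n}$ is concave, and $\int g^{-1/n}d\mu_y\ge1$ by Jensen's inequality. Therefore $\binom mn\beta^n\ge t^{-k}V_t\,\nu$, and
$$(\beta+s\Theta)^m\ge\binom mns^k\beta^n\wedge\Theta^k\ge\frac{t^{-k}V_t}{s^{-k}V_s}\,\omega_s^m.$$
Finally, $t^{-k}V_t$ is a polynomial in $t$ with positive constant term, so the ratio is at least $1-Ct$. ∎

**Proposition 5.2.** *There is a smooth function $\psi$ on $M^\circ$, bounded above, with*
$$\beta\le(1+C\varepsilon)\omega_s+dd^c\psi,\qquad\psi=O_*(\varepsilon).$$
*Moreover, $\varphi_t-\varphi=O_*(\varepsilon)$.*

*Proof.* We have $\beta=\chi+t\,f_*(\kappa\wedge\Theta^k)+dd^c\bar\varphi_t$. Expanding $\Theta$ gives
$$f_*(\kappa\wedge\Theta^k)=f_*\kappa^{k+1}+CL\chi+dd^cw_1,\qquad w_1(y)=\sum_{j=0}^{k-1}\int_{F_y}\hat\rho\,\Theta^j\wedge\kappa^{k-j},$$
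where $|w_1|\le CL^2$. By Lemma 4.1, there is a constant $C_2$ such that
$$\beta+s\Theta\le(1+C_2tL)\,\omega_s+dd^c\psi,\tag{5.2}$$
where
$$\psi=\bar\varphi_t+t(w+w_1)+s\hat\rho-(1+C_2tL)\varphi_s.$$
This function is bounded above, so it extends to a quasi-psh function on $M$. By Lemma 5.1(i),
$$\psi=\varphi_t-\varphi_s+O_*(\varepsilon).\tag{5.3}$$
In particular, $|\int\psi\,d\mu|\le C\varepsilon$.

Take the trace of (5.2) with respect to $\omega_s$. By Lemma 5.1(iii) and the arithmetic–geometric mean inequality,
$$\Delta_{\omega_s}\psi\ge-CtL-2m\,1_{\{\ell>L\}}.$$
This holds on $M$ as distributions, because any mass of $dd^c\psi$ on $f^{-1}(D)$ is nonnegative. Lemma 2.1 gives $\psi\le C\varepsilon$. By (5.3), $(\varphi_t-\varphi_s)_+=O_*(\varepsilon)$.

The same argument applies with $s$ and $t$ interchanged and the same $L$. Hence $\varphi_t-\varphi_s=O_*(\varepsilon)$, and so $\psi=O_*(\varepsilon)$.

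Now put $t_j=2^{-j}t$ and $L_j=A\log(1/t_j)$. We have $\varphi_t-\varphi=\sum_j(\varphi_{t_j}-\varphi_{t_{j+1}})$ in $L^1$. Also $\sum t_jL_j^2\le C\varepsilon$ and $\sum e^{-cL_j}\le Ce^{-cL}$. This proves the last assertion. ∎

## 6. Proof of the theorem

### 6.1. The distance estimate

Put $\delta=\sqrt t\,L^2$. We apply Proposition 3.1 with $C\varepsilon$ in place of $\varepsilon$ and with $\sigma=e^{-c_1L}$. Here $c_1$ is small enough that the errors $Ce^{-cL}$ in Proposition 5.2 are below $\sigma^{2m+3}$, and $A$ is large enough that $\sigma\le t$. The resulting error in distances is $C\sqrt\varepsilon L=C\delta$.

**Upper bound for $d_t$.** Let $u$ be $1$-Lipschitz for $d_t$. By Lemma 5.1(ii) and Proposition 5.2, Proposition 3.1 applies to $v=\bar u$ on $(M,\omega_{t/2})$. By Chebyshev's inequality,
$$|u(x)-u(x')|\le d_{t/2}(x,x')+C\delta$$
for all $x,x'$ outside a set of measure $Ct^{-1}e^{-cL}$.

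Apply this to the distance functions from the points of a $t$-net in $(M,d_t)$. By (H1), we can take a net with at most $Ct^{-2m}$ points. For large $A$, we conclude that $d_t\le d_{t/2}+C\delta$ for pairs of points outside a set of measure $Ce^{-cL}$.

Any path in $N^\circ$ lifts to a path in $M^\circ$ with prescribed endpoints. So (K2) gives $\limsup_{s\to0}d_s(x,x')\le d_0(f(x),f(x'))$ for $x,x'\in M^\circ$. Summing the preceding estimate over $t_j=2^{-j}t$ gives
$$d_t(x,x')\le d_0(f(x),f(x'))+C\delta\tag{6.1}$$
for $x,x'\in M^\circ$ outside a set of measure $Ce^{-cL}$.

**Lower bound for $d_t$.** Let $v$ be bounded and $1$-Lipschitz on $(N^\circ,d_0)$. Then
$$dv\wedge d^cv\le\omega\le\omega_t+dd^c(\varphi-\varphi_t).$$
Propositions 5.2 and 3.1 give
$$|v(f(x))-v(f(x'))|\le d_t(x,x')+C\delta\tag{6.2}$$
for $x,x'\in M^\circ$ outside a set, depending on $v$, of measure $Ce^{-cL}$.

**Removing the exceptional sets.** Put $r_t=e^{-c_2L}$. If $c_2$ is small, (H1) shows that no $d_t$-ball of radius $r_t$ is contained in these exceptional sets. Take $A$ large enough that $r_t\le t$. Define
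$$o_t(x)=\sup\{d_0(f(x),f(z)):z\in M^\circ,\ d_t(x,z)\le r_t\}.$$
Given $x,x'\in M^\circ$, apply (6.1) and (6.2) at points within $r_t$ of $x$ and $x'$, taking $v=\min\{d_0(f(x),\cdot),\,d_0(f(x),f(x'))\}$. We obtain
$$\big|d_t(x,x')-d_0(f(x),f(x'))\big|\le C\delta+o_t(x)+o_t(x').\tag{6.3}$$

### 6.2. The upper bound in (b)

By (K1), (4.1) and (4.2), we have $\omega\le e^{C\ell}\omega_t$ and $|d\ell|_{\omega_t}\le e^{C\ell}$. Put $G_t=\{x\in M^\circ:\ell\le c_3L\}$, with $c_3$ small. For $x\in G_t$, the $d_t$-ball of radius $r_t$ about $x$ stays in $\{\ell\le c_3L+1\}$, and so $o_t(x)\le\sqrt{r_t}\le\delta$. Thus the left side of (6.3) is at most $C\delta$ on $G_t\times G_t$.

In particular, $d_t\to d_0\circ(f\times f)$ pointwise on $M^\circ\times M^\circ$. Let $Z$ be the completion of $(N^\circ,d_0)$. Passing to the limit in (H1) gives
$$\nu(B_Z(z,r))\ge cr^{2m}\qquad(z\in Z,\ r\le R).\tag{6.4}$$
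Hence $Z$ is compact.

The complement of $G_t$ has measure at most $Ce^{-cL}$. For large $A$, (H1) and (6.4) show that $G_t$ is $t$-dense in $(M,d_t)$ and that $f(G_t)$ is $t$-dense in $Z$. Therefore
$$d_{GH}((M,d_t),Z)\le C\delta=CA^2\sqrt t\log^2(1/t).$$
It remains to identify $Z$ with $N$.

### 6.3. Proof of (a)

Since $\omega\ge c\chi$, the inclusion of $N^\circ$ extends to a continuous surjection $\Pi:Z\to N$. We show that each fibre $K=\Pi^{-1}(y_0)$ is a point.

The set $K$ is the decreasing intersection of the closures in $Z$ of the sets $U\cap N^\circ$, where $U$ runs through a basis of connected neighbourhoods of $y_0$. These sets are connected because $N$ is normal. So $K$ is connected. It therefore suffices to show that $u(K)$ is finite for every $1$-Lipschitz function $u$ on $Z$.

Embed a neighbourhood of $y_0$ in a complex vector space with $y_0=0$. In generic coordinates, every coordinate projection $\pi_I$ to $\mathbb C^n$ is a branched cover near $y_0$. Write $\omega=dd^c\Phi$ locally, with $\Phi$ bounded. Each $(\pi_I)_*\Phi$ extends to a bounded psh function on a ball.

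Let $\lambda(r)r^{2n-2}$ be the total mass of the currents $dd^c(\pi_I)_*\Phi$ on $B_r$. By the Lelong–Jensen formula, $\lambda$ is nondecreasing and $\int_0\lambda(r)\,dr/r<\infty$. Hence
$$\lambda(r)\log(1/r)\le2\int_r^{\sqrt r}\lambda(s)\,\frac{ds}s\longrightarrow0\qquad(r\to0).$$

Fix $a>0$. Lemma 4.2 gives sets $\Lambda_r$ with at most $q$ points, where $q$ is independent of $r$ and $a$, such that
$$S_r=\{y\in N^\circ:|y|<r/2,\ \operatorname{dist}(u(y),\Lambda_r)>a\}$$
has $\chi^n$-measure at most $Ce^{-ca^2/\lambda(r)}$. This decays faster than every power of $r$. Since $\nu$ has $L^p$ density, so does $\nu(S_r)$.

For $z\in K$, the set $B_Z(z,cr)\cap N^\circ$ lies in $\{|y|<r/2\}$. By (6.4), it is not contained in $S_r$ when $r$ is small. Thus $u(K)$ lies within $a+cr$ of $\Lambda_r$. Since $a$ is arbitrary, $u(K)$ has at most $q$ points.

So $\Pi$ is a homeomorphism, and $d_0$ extends continuously to $N$. The proof of (6.3) now applies to all $x,x'\in M$. Since $\omega_t\ge c\chi$, we have $\sup_Mo_t\to0$. This proves (a) and the upper bound in (b).

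### 6.4. Proof of (c)

Solutions with minimal singularities of Monge–Ampère equations with $L^p$ density in a big class are locally Hölder continuous on the ample locus [DDGHKZ, Theorem D]. Applied on $N'$, this shows that $\varphi$ is $C^\alpha$ near the compact set $K\subset N_{\rm reg}$, for some $\alpha\in(0,1)$.

We now argue as in [Li3]. Let $u$ be $1$-Lipschitz for $d_0$, so that $du\wedge d^cu\le\omega$. On coordinate balls near $K$, the Hölder bound on $\varphi$ gives
$$\int_{B_r}|du|^2\,dV\le C\int_{B_r}\omega\wedge\chi^{n-1}\le C_Kr^{2n-2+\alpha}.$$
Morrey's lemma gives a uniform $C^{\alpha/2}$ bound for $u$ near $K$. Since $\omega_t\ge c\chi$, we get $o_t\le C_Kr_t^{\alpha/2}$ on $f^{-1}(K)$. This is at most $C_Kt$ if $A$ is large, and (6.3) proves (c).

### 6.5. The lower bound in (b)

We first improve (6.4) to
$$\nu(B_{d_0}(y,r))\ge cr^{2n}\qquad(y\in N,\ r\le R).\tag{6.5}$$
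By (4.1) and (K1), $\Delta_{\omega_t}\ell\le C$ on $M^\circ$. Multiply by $(1/\ell-1/b)_+$, integrate by parts, and let $b\to\infty$. This gives
$$\int|\nabla\log\ell|_{\omega_t}^2\,d\mu\le C.$$

The segment inequality [CC, Theorem 2.11] says that for $g\ge0$, the integral of $g$ along a minimizing geodesic from $x$ to $x'$ has $\mu\otimes\mu$-average at most $CR\int g\,d\mu$. Apply it to $g=|\nabla\log\ell|_{\omega_t}$ and use Fatou's lemma. For almost every $(x,x')$, there is a sequence $t\to0$ along which minimizing $d_t$-geodesics from $x$ to $x'$ stay in a fixed compact subset of $M^\circ$. By (a), their projections subconverge to a minimizing $d_0$-geodesic contained in $N^\circ$.

Thus almost every $y\in N^\circ$ is joined to almost every other point by a minimizing geodesic in $N^\circ$. Also $\operatorname{Ric}(\omega)=\frac12\varpi\ge0$ there. The usual proof of the Bishop–Gromov inequality in polar coordinates at $y$ therefore applies. It gives (6.5) for these $y$, and hence for all $y$ by density.

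Next fix a coordinate patch $W\Subset M^\circ$ on which $f$ is a projection, and a smaller patch $W'\Subset W$. By (K2), a $d_t$-ball of radius $r\le c\sqrt t$ centred in $W'$ stays in $W$ and has measure at most $Cr^{2n}(r/\sqrt t)^{2k}$. So $(M,d_t)$ contains an $r$-separated set with at least $ct^kr^{-2m}$ points.

Suppose $d_{GH}((M,d_t),(N,d_0))<r/4$. Then $(N,d_0)$ contains an $r/2$-separated set with the same number of points. By (6.5), such a set has at most $Cr^{-2n}$ points. Hence $r^{2k}\ge ct^k$. This is false when $r$ is a small enough fixed multiple of $\sqrt t$. Therefore $d_{GH}((M,d_t),(N,d_0))\ge c\sqrt t$, and the theorem is proved. ∎
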